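\documentclass{amsart}
\usepackage{amssymb,tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\DeclareMathOperator{\CAT}{CAT}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title[Transcendental growth rates]{Growth rates, generating sets, \\ and transcendence in products of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an eight-element generating set for $F_2\times F_2$ whose exponential growth rate is transcendental. So the growth rates of linear groups, of biautomatic groups, and of $\CAT(0)$ groups need not be algebraic. More generally, the product of a non-abelian free group of finite rank with a finitely generated group $K$ has a transcendental growth rate exactly when $K$ has exponential growth.
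\end{abstract}

\maketitle

\section{Introduction}

Suppose $A$ is a finite generating set for a group $G$. Words on $A$ may use the elements of $A$ and their inverses. Write $|w|$ for the number of letters in a word $w$, write $|g|_A$ for the least length of a word representing $g\in G$, and let $\gamma_A(n)$ be the number of $g$ with $|g|_A\le n$. The \emph{growth rate} of $G$ with respect to $A$ is
$$\omega(G,A)=\lim_{n\to\infty}\gamma_A(n)^{1/n}.$$
Its value depends on $A$. Whether it exceeds $1$, in which case $G$ has \emph{exponential growth}, does not.

If the \emph{growth series} $\sum_g x^{|g|_A}$ is a rational function, then $\omega(G,A)$ is an algebraic number. This is so for every finite generating set of a hyperbolic group \cite{Cannon,ECHLPT}, and whenever $A$ supports an automatic structure consisting of geodesics. For right-angled Artin and Coxeter groups with their standard generators, the growth rate is either $1$ or a Perron number \cite{KT}. Are all the growth rates of a linear group algebraic? What about an automatic group, or a $\CAT(0)$ group? To the best of our knowledge these questions have been open. One example answers all three in the negative.

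\begin{thm}\label{main}
The growth rate of $G=F_2\times F_2=F(a,b)\times F(c,d)$ with respect to
$$A=\{a,\ a^{-1}ba,\ a^{-2}ba,\ b,\ bc,\ bc^{-1},\ bd,\ bd^{-1}\}$$
is transcendental.
\end{thm}

This $G$ is a right-angled Artin group and a subgroup of $\mathrm{SL}_4(\Z)$, and it is biautomatic and $\CAT(0)$. With respect to $\{a,b,c,d\}$ its growth rate is $3$. The second factor can be replaced by any group of exponential growth:

\begin{thm}\label{general}
Suppose $K$ and $L$ are finitely generated groups, $K$ has exponential growth, and $L$ has a rational growth series for some finite generating set. Then $(F_2\ast L)\times K$ has infinitely many transcendental growth rates.

For $m\ge2$ and any finitely generated group $K$, the product $F_m\times K$ has a transcendental growth rate if and only if $K$ has exponential growth.
\end{thm}

Erschler \cite{Erschler} found a continuum of growth rates among small cancellation groups, so some of those are transcendental. The closest earlier result is due to Bodart and Osin \cite[Section~3]{BO}: if $H$ is finitely presented and has unsolvable word problem, then all the growth rates of $H\ast\Z$ are transcendental. Their reason is that these numbers cannot be computed, and their groups are not linear, automatic, or $\CAT(0)$. Stoll \cite{Stoll} showed that a higher Heisenberg group has a transcendental growth \emph{series}, but its growth rate is $1$.

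Our generating set adapts an idea of Hoda and Riley \cite{HR}. They replace $d$ by $db^{-1}$, so that a step in one factor comes with a step in the other. This creates arbitrarily long isometric cycles, in which the routes along the two sides of an $a$-corridor are tied in length. (Elvey Price \cite{EP} had earlier found a Cayley graph of $F_2\times F_2$ that is not minimally almost convex.) In Theorem~\ref{main} each $b$ comes with a free step in the second factor. For the purpose of counting, this shortens $b$ to length $1-\theta$, where $\theta=\log3/\log\omega(G,A)$ depends on the very number we are seeking. The generators $a^{-1}ba$ and $a^{-2}ba$ then produce corridors whose two sides stay almost tied forever, the gap between them moving by a rotation through $\theta$. The upshot is an equation relating $\omega(G,A)$ to Hecke--Mahler series of slope $\theta$.

Theorem~\ref{main} rules out even approximate descriptions of the word metric by automata. Call an infinite set of words on $A$ \emph{asymptotically geodesic} when $|w|/|w|_A\to1$ as $|w|\to\infty$ within it. If such a set maps bijectively to $G$, then it too has growth rate $\omega(G,A)$. An unambiguous context-free language has an algebraic generating function \cite{CS}, and so an algebraic growth rate. Therefore:

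\begin{cor}\label{cor}
For $G$ and $A$ as in Theorem~\ref{main}, no regular language, and no unambiguous context-free language, is asymptotically geodesic and maps bijectively to $G$.
\end{cor}

\section{Proof}

We treat both theorems together. Let $F=F(a,b)$, $e=a^{-1}ba$ and $f=a^{-2}ba$. Let $A_L$ be a finite generating set for $L$ with rational growth series $1+\lambda(x)$. Let $C=C^{-1}$ be a finite generating set for $K$ that contains $1$, and put $q=\omega(K,C)>1$. Then
$$A_0=\{a,b,e,f\}\cup A_L\qquad\text{and}\qquad A=\{a,e,f\}\cup A_L\cup bC$$
generate $F\ast L$ and $G=(F\ast L)\times K$, respectively. Write $\omega=\omega(G,A)$. Theorem~\ref{main} concerns the case where $L$ is trivial, $C=\{1,c^{\pm1},d^{\pm1}\}$, and $q=3$.

Our first lemma trades the factor $K$ for a change in the length of $b$.

\begin{lem}\label{discount}
We have $\omega\ge q+1$, and $q/\omega\to1$ if $q\to\infty$ while $A_0$ is fixed. Let $\theta=\log q/\log\omega\in(0,1)$. Let $\|\cdot\|$ be the word length on $F\ast L$ in which $b$ has length $1-\theta$ and the other elements of $A_0$ have length $1$. Then $\widehat Z(x)=\sum_{g\in F\ast L}x^{\|g\|}$ is finite for $0<x<1/\omega$ and infinite at $x=1/\omega$.
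\end{lem}

\begin{proof}
For a word $w$ on $A_0$, let $j(w)$ count its letters $b^{\pm1}$. We have $|(g,k)|_A\le n$ exactly when $g$ is represented by some $w$ with $|w|\le n$ and $k\in C^{j(w)}$. So
$$\gamma_A(n)=\sum_{|g|_{A_0}\le n}|C^{J(g,n)}|,$$
where $J(g,n)$ is the largest $j(w)$ among words of length at most $n$ that represent $g$. Also $q^j\le|C^j|\le c_\varepsilon(1+\varepsilon)^jq^j$ for every $\varepsilon>0$ and a suitable constant $c_\varepsilon$. The positive words on $a,b$ now give $\gamma_A(n)\ge(q+1)^n$.

For $0<x<1/q$, let $W_x(g)$ be the maximum of $x^{|w|}q^{j(w)}$ over the words representing $g$, and let $W_x=\sum_gW_x(g)$. Then
$$W_x\le\sum_n\gamma_A(n)x^n\qquad\text{and}\qquad\gamma_A(n)x^n\le c_\varepsilon(1+\varepsilon)^nW_x.$$
So $W_x$ is finite when $x<1/\omega$ and infinite when $x>1/\omega$. Summing over all reduced words shows that $W_x$ is finite if $2|A_0|x(1+qx)<1-qx$. For any fixed value of $qx<1$, this holds once $q$ is large. So $q/\omega\to1$.

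Put $x_0=1/\omega$, so that $qx_0=x_0^{1-\theta}$. If $x<x_0$, then $x^{\|g\|}\le W_{x'}(g)$ for all $g$, provided $x'$ is sufficiently close to $x_0$. If $x_0<x<1$, the reverse inequality holds. So $\widehat Z$ is finite below $x_0$ and infinite above it.

Suppose $\widehat Z(x_0)<\infty$. For large $\rho$, the finite set $D=\{g\mid\rho<\|g\|\le\rho+1\}$ satisfies $\sum_{g\in D}x^{\|g\|}<1$ at $x=x_0$, and hence at some $x>x_0$. By cutting up a geodesic, any $g$ can be written as a product of elements of $D$ and one element of length at most $\rho$, with the lengths adding to $\|g\|$. So $\widehat Z(x)<\infty$, a contradiction.
\end{proof}

Fix this $\theta$, keep $x_0=1/\omega$, and let $Z(x)=\sum_{g\in F}x^{\|g\|}$. For $x<x_0$, the normal form in $F\ast L$ gives $\lambda\cdot(Z-1)<1$ and $1/\widehat Z=1/Z-\lambda/(1+\lambda)$. So the series $\lambda$ converges at $x_0$, and
\begin{equation}\label{limit}
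\lim_{x\uparrow x_0}\frac1{Z(x)}=\frac{\lambda(x_0)}{1+\lambda(x_0)}\in\Q(x_0).
\end{equation}

\medskip

Next we compute $Z=Z(x)$ for $0<x<x_0$. Write
$$y=x^{1-\theta},\qquad X=\frac1{1-x},\qquad Y=\frac1{1-y}.$$
Let $\Gamma$ be the Cayley graph of $F$ with respect to $\{a,b,e,f\}$, with the metric $d$ given by $\|\cdot\|$. Let $E_g$ be the $a$-edge from $g$ to $ga$. The \emph{block} $\Pi_g$ is the translate by $g$ of the subgraph in Figure~\ref{block}. Its \emph{sides}, numbered $1,2,3$, are $E_g$, $E_{ga}$, $E_{gb}$. Every edge of $\Gamma$ is in a block, and every $a$-edge is the $i$-th side of exactly one block for each $i$.

\begin{figure}[ht]
\begin{tikzpicture}[>=stealth,scale=1.1]
\node (l) at (0,0) {$1$};
\node (v) at (2.4,0) {$a$};
\node (r) at (4.8,0) {$a^2$};
\node (p) at (0,1.7) {$b$};
\node (q) at (2.4,1.7) {$ba$};
\draw[->,very thick] (l) -- node[below] {\small side 1} (v);
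\draw[->,very thick] (v) -- node[below] {\small side 2} (r);
\draw[->,very thick] (p) -- node[above] {\small side 3} (q);
\draw[->] (l) -- node[left] {\small $b$} (p);
\draw[->] (v) -- node[left] {\small $e$} (q);
\draw[->] (r) -- node[above right] {\small $f$} (q);
\end{tikzpicture}
\caption{The block $\Pi_1$. Its three sides are $a$-edges. The $b$-edge has length $1-\theta$ and the other edges have length $1$.}
\label{block}
\end{figure}

Form a graph $\mathcal T$ whose nodes are the blocks and the $a$-edges, by joining each block to its sides. This is a tree, because collapsing each $\Pi_g$ onto $E_g$ turns it into the Cayley graph of $F$ with respect to $\{a,b\}$. The nodes containing a given vertex $g$ are $E_g$, $E_{ga^{-1}}$, and the blocks adjacent to these two. They span a subtree, since both edges are sides of $\Pi_{ga^{-1}}$. So a path in $\Gamma$ can only pass between the three branches of $\mathcal T$ at an $a$-edge by visiting an end of that edge. Each $a$-edge is a geodesic, as $a\notin\langle b\rangle$. It follows that blocks are isometrically embedded.

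The \emph{$i$-th branch} at $E_1$ is the one containing the block whose $i$-th side is $E_1$. For $\delta\in[-1,1]$ define
$$U_i(\delta)=\sum_g x^{\min\{d(1,g),\ \delta+d(a,g)\}},\qquad V_i(\delta)=1+\sum_{j\ne i}U_j(\delta),$$
where the first sum is over the $g$ for which $E_g$ is a node of the $i$-th branch. Then $U_i(\delta)\le(1+1/x)Z$, and
\begin{equation}\label{total}
1+\sum_iU_i(1)=Z,\qquad 1+\sum_iU_i(-1)=Z/x.
\end{equation}

\begin{claim}\label{recursion}
These functions satisfy
\begin{align}
U_1(\delta)&=x^\delta V_2(1)+yV_3(\min\{\delta+\theta,1\}),\label{U1}\\
U_2(\delta)&=xV_1(-1)+\begin{cases}x^{2+\delta}V_3(-1)&\text{if }\delta\le-\theta,\\ xyV_3(\delta+\theta-1)&\text{if }-\theta\le\delta\le0,\\ xyV_3(\theta-1)&\text{if }\delta\ge0,\end{cases}\label{U2}\\
U_3(\delta)&=\begin{cases}yV_1(\delta+\theta)+x^{1+\delta}V_2(0)&\text{if }\delta\le1-\theta,\\ yV_1(1)+xyV_2(\delta+\theta-1)&\text{if }\delta\ge1-\theta.\end{cases}\label{U3}
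\end{align}
\end{claim}

\begin{proof}
Give the initial and terminal vertices of side $i$ of $\Pi_1$ the values $0$ and $\delta$. Give any other vertex the minimum, over these two, of value plus distance. From Figure~\ref{block}, the values at $(1,a,a^2,b,ba)$ are
$$\begin{array}{ll}
(0,\ \delta,\ 1+\delta,\ 1-\theta,\ 1+\min\{\delta,1-\theta\})&\text{if }i=1,\\
(1,\ 0,\ \delta,\ 2+\min\{\delta,-\theta\},\ 1+\min\{\delta,0\})&\text{if }i=2,\\
(1-\theta,\ 1+\min\{\delta,1-\theta\},\ 1+\delta,\ 0,\ \delta)&\text{if }i=3.
\end{array}$$
If side $j\ne i$ runs from a vertex of value $\alpha$ to one of value $\alpha'$, then it and the two branches beyond it contribute $x^\alpha V_j(\alpha'-\alpha)$ to $U_i(\delta)$. Adding the two contributions gives the formulas.
\end{proof}

To solve these equations we use the bounded functions
$$T(\delta)=\sum_{n\ge1}(xy^n-x^{n+\delta})^+,\qquad B(\delta)=\sum_{n,k\ge1}(x^ky^n-x^{n+\delta})^+,$$
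where $u^+=\max\{u,0\}$. The $(n,k)$-term is positive exactly when $k<n\theta+\delta$. Separating the terms with $n=1$ or $k=1$ gives
\begin{equation}\label{TB}
\begin{aligned}
&T(\delta)=yT(\delta+\theta),\quad B(\delta)=yB(\delta+\theta)&&\text{if }\delta\le1-\theta,\\
&T(\delta)=xyY-x^{1+\delta}X&&\text{if }\delta\ge1-\theta,\\
&B(\delta)=T(\delta)+xB(\delta-1)=T(\delta)+xyB(\delta+\theta-1)&&\text{if }\delta\le1.
\end{aligned}
\end{equation}
Set
$$\tau_k=\sum_{n\ge1}(x^ky^n-x^n)^+,\qquad\beta=\sum_{k\ge1}\tau_k,\qquad\xi=1+xY-xX-(1-x)\beta.$$
So $T(0)=\tau_1$, $xT(-1)=\tau_2$, $B(0)=\beta$, $xB(-1)=\beta-\tau_1$, and $B(1)=x(Y-X+\beta)$.

\begin{lem}\label{rotation}
Suppose $\phi:[0,1]\to\R$ is bounded and, for some constants $\alpha_0,\alpha_1,\sigma_0,\sigma_1$,
$$\phi(\delta)=\begin{cases}\alpha_0+\sigma_0x^\delta+y\phi(\delta+\theta)&\text{on }[0,1-\theta],\\ \alpha_1+\sigma_1x^\delta+xy\phi(\delta+\theta-1)&\text{on }[1-\theta,1].\end{cases}$$
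Then $\phi(\delta)=\alpha_0Y+\sigma_0Xx^\delta+\dfrac{\sigma_0-\sigma_1}{xX}B(\delta)$.
\end{lem}

\begin{proof}
By \eqref{TB}, the proposed function satisfies the same equations, perhaps with a different $\alpha_1$. Subtracting it, we may assume $\alpha_0=\sigma_0=\sigma_1=0$. Then $\phi(0)=y\phi(\theta)$, and so $\phi(1)=\alpha_1+x\phi(0)$. The two expressions for $\phi(1-\theta)$ give $y\phi(1)=\alpha_1+xy\phi(0)$. So $y\alpha_1=\alpha_1$, and $\alpha_1=0$. Now $\sup|\phi|\le y\sup|\phi|$, whence $\phi=0$.
\end{proof}

\begin{claim}\label{identity}
Let $\kappa=1/Z$, and define
\begin{gather*}
p=\frac\xi{2X},\qquad t=\frac{((1-y)X+2y)\,p-x}{2y+(1+y)\kappa},\\
2h=X(1+x\kappa)\,t+(3X+2\tau_2)\,p-1-xY+(1-x)\tau_1.
\end{gather*}
Then
\begin{equation}\label{key}
\xi h=xXY(1+\kappa)\,t+(X-\tau_1)\,p.
\end{equation}
\end{claim}

\begin{proof}
We will find five linear relations between the positive numbers
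$$P=V_2(1),\quad M=V_2(0),\quad Q=xV_1(-1),\quad N=xV_3(-1),\quad R=U_2(0).$$

We begin on $[0,1]$. There $U_2=R$ by \eqref{U2}. So $Z=P+R$ by \eqref{total}, and also $V_3=1+R+U_1$ and $V_1+V_3=V_2+1+2R$. Iterating \eqref{U1} gives
\begin{equation}\label{solU1}
U_1(\delta)=yY(1+R)+P\sum_{n\ge0}\max\{x^{n+\delta},xy^n\}=yY(1+R)+P\big(Xx^\delta+T(\delta)\big).
\end{equation}
Adding \eqref{U1} and \eqref{U3} shows that $V_2=1+U_1+U_3$ satisfies Lemma~\ref{rotation} with $\alpha_0=\alpha:=1+y+2yR$, $\alpha_1=\alpha+yP$, $\sigma_0=P+xM$ and $\sigma_1=P$. So
\begin{equation}\label{solV2}
V_2(\delta)=\alpha Y+(P+xM)Xx^\delta+(1-x)MB(\delta)\qquad\text{on }[0,1].
\end{equation}
Evaluate $V_2(1)-xV_2(0)$ using \eqref{solV2}. Then use the result to eliminate $\alpha$ from \eqref{solV2} at $\delta=0$. This gives
\begin{align}
XP&=Y(1+y+2yR+xM),\label{a}\\
2XP&=\xi M.\label{b}
\end{align}

Next let $\phi(\delta)=V_3(\delta-1)-PB(\delta-1)$ for $\delta\in[0,1]$, and expand $V_3=1+U_1+U_2$ using \eqref{U1} and \eqref{U2}. For $\delta\le1-\theta$ we get, with the help of \eqref{TB},
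$$\phi(\delta)=1+Q+(N+P/x)x^\delta+y\phi(\delta+\theta).$$
For $\delta\ge1-\theta$, equations \eqref{solU1} and \eqref{TB} give $yV_3(\delta+\theta-1)=yY(1+R)+P(Xx^\delta+T(\delta-1))$, and therefore
$$\phi(\delta)=1+Q+yY(1+R)+(XP/x)x^\delta+xy\phi(\delta+\theta-1).$$
So Lemma~\ref{rotation} applies. Multiplying its conclusion at $\delta=0$ by $x$ yields
$$N-(\beta-\tau_1)P=xY(1+Q)+X(P+xN)+((1-x)N-P)\beta,$$
which rearranges to
\begin{equation}\label{c}
\xi N=xY(1+Q+N)+(X-\tau_1)P.
\end{equation}

By \eqref{total}, $V_1(-1)+V_3(-1)=Z/x+1+U_2(-1)$. By \eqref{U2}, $U_2(-1)=Q+N$. So
\begin{equation}\label{d}
N+Q=X(Z+x).
\end{equation}

Finally let $\Delta=U_1-U_3=V_3-V_1$. On $[0,1]$ this equals $2U_1+1-V_2$, so by \eqref{solU1} and \eqref{solV2},
$$\Delta(\delta)=(P-xM)Xx^\delta+2PT(\delta)-(1-x)MB(\delta).$$
For $\delta\le0$, both sides satisfy the recursion $\Delta(\delta)=(P-xM)x^\delta+y\Delta(\delta+\theta)$, by \eqref{U1}, \eqref{U3} and \eqref{TB}. So the formula holds on all of $[-1,1]$. Evaluating $x\Delta(-1)$ and eliminating $\beta$ by means of \eqref{b}, we get
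\begin{equation}\label{e}
N-Q=(3X+2\tau_2)P-(1+xY-(1-x)\tau_1)M.
\end{equation}

Now \eqref{b} says $P/M=p$. Substituting $R=Z-P$ and $1=\kappa Z$ into \eqref{a} gives $Z/M=t$. Adding \eqref{d} and \eqref{e} gives $N/M=h$. As $1+Q+N=X(1+\kappa)Z$ by \eqref{d}, dividing \eqref{c} by $M$ gives \eqref{key}.
\end{proof}

The series $\tau_k$ and $\beta$ are continuous in $x\in(0,1)$. So \eqref{key} continues to hold at $x=x_0$, where $y=q/\omega$ and $\kappa$ is the limit in \eqref{limit}. From now on $x$, $y$ and $\kappa$ have these values.

\begin{claim}\label{algebraic}
If $\omega$ and $q$ are algebraic, then so is $\beta$.
\end{claim}

\begin{proof}
The numbers $x$, $y$ and $\kappa$ are algebraic. So are $\tau_1$ and $\tau_2$, each being the difference of two geometric series. Thus $p$, $t$ and $h$ are given by affine functions of $\xi$ with algebraic coefficients and positive slopes. This makes \eqref{key} an equation of degree exactly two for $\xi$, with algebraic coefficients. So $\xi$ is algebraic, and hence $\beta$ is.
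\end{proof}

\medskip

We turn to the arithmetic of $\beta$. It is the difference of the values at $(y,x)$ and $(x,1)$ of the Hecke--Mahler series $\sum_{1\le k<n\theta}z_1^nz_2^k$. For irrational $\theta$, the transcendence of a single such value is due to Loxton and van der Poorten \cite{LP}; see also \cite{BL}. Since we need a difference of two values, we give a proof. It follows the method of Luca, Ouaknine and Worrell \cite{LOW1,LOW2}, in which a shift makes the series sparse and the Subspace Theorem is then applied.

We use two standard results. Let $\mathbb K\subset\R$ be a number field, and let $S$ be a finite set of its places that includes the archimedean ones. Normalize the absolute values so that the product formula holds and the place $v_*$ coming from $\mathbb K\subset\R$ has the usual absolute value. Let $H(\mathbf w)=\prod_v\max_l|w_l|_v$, the product being over all places.
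\begin{enumerate}
\item[(I)] (A case of the Subspace Theorem \cite[\S7.2]{BG}.) Suppose $\ell$ is a linear form over $\mathbb K$ in which $w_m$ has a non-zero coefficient, and $\varepsilon>0$. The non-zero vectors $\mathbf w$ of $S$-integers with
$$|\ell(\mathbf w)|\prod_{v\in S,\ (l,v)\ne(m,v_*)}|w_l|_v\le H(\mathbf w)^{-\varepsilon}$$
lie in finitely many proper linear subspaces.
\item[(II)] (The unit equation theorem \cite[\S7.4]{BG}, applied to a minimal vanishing subsum.) If infinitely many terms of a sequence of tuples of $S$-units satisfy the same non-trivial linear relation over $\mathbb K$, then the ratio of some two coordinates takes the same value infinitely often.
\end{enumerate}

\begin{lem}\label{HM}
If $\theta$ is irrational and $x$ and $y=x^{1-\theta}$ are algebraic, then $\beta$ is transcendental.
\end{lem}

\begin{proof}
For $u=(n,k)\in\Z^2$ put
$$\epsilon(u)=n\theta-k,\qquad\chi(u)=x^ky^n=x^{n-\epsilon(u)},\qquad\psi(u)=x^n.$$
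Then $\beta=\sum_{u\in\mathcal C}(\chi(u)-\psi(u))$, where $\mathcal C=\{u\mid k\ge1,\ \epsilon(u)>0\}$.

Let $r_i/s_i$ be the convergents of $\theta$. Take $i$ to be large and even, and put $u_0=(s_i,r_i)$, $u'=(s_{i+1},r_{i+1})$ and $\nu=s_{i+1}$. Then $0<-\epsilon(u')<\epsilon(u_0)$, and $|\epsilon(n,k)|\ge\epsilon(u_0)$ whenever $0<n<\nu$. List the points with $n\ge1$ and $0<\epsilon<\epsilon(u_0)$ as $u_j=(n_j,k_j)$, where $n_1<n_2<\cdots$. We have
\begin{equation}\label{gaps}
\nu\le n_1\le2\nu\qquad\text{and}\qquad\nu\le n_{j+1}-n_j\le2\nu.
\end{equation}
The lower bounds come from the inequality just stated. The upper bounds hold because if $u$ is the origin or is on the list, then one of $u+u'$ and $u+u'+u_0$ is on the list.

The translate $\mathcal C+u_0$ is the part of $\mathcal C$ where $k>r_i$ and $\epsilon>\epsilon(u_0)$. Its complement in $\mathcal C$ is the disjoint union of $\{u_1,u_2,\ldots\}$ and the part of $\mathcal C$ where $k\le r_i$. The sums of $\chi$ and $\psi$ over this last part are
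$$\Sigma_\chi=Y\sum_{k=1}^{r_i}x^ky^{\lceil k/\theta\rceil}\qquad\text{and}\qquad\Sigma_\psi=X\sum_{k=1}^{r_i}x^{\lceil k/\theta\rceil}.$$
Write $\chi_j=\chi(u_j)$ and $\psi_j=\psi(u_j)$. Then $(1-\chi_0)\sum_{\mathcal C}\chi=\Sigma_\chi+\sum_{j\ge1}\chi_j$, and likewise for $\psi$. So the number
$$\Lambda=(1-\chi_0)(1-\psi_0)\beta-(1-\psi_0)\Sigma_\chi+(1-\chi_0)\Sigma_\psi$$
satisfies
$$\Lambda=\sum_{j\ge1}(\chi_j-\psi_j-\psi_0\chi_j+\chi_0\psi_j).$$
Name the signed terms of this series $w_1,w_2,\ldots$, in order. The four in the $j$-th bracket have absolute values equal to $x$ to the powers
\begin{equation}\label{exponents}
n_j-\epsilon(u_j),\qquad n_j,\qquad n_j+s_i-\epsilon(u_j),\qquad n_j+s_i-\epsilon(u_0).
\end{equation}
So $|w_{4j-3}|\ge x^{n_j}$ and $\sum_{l\ge4j-3}|w_l|\le4Xx^{n_j-1}$.

Suppose $\beta$ is algebraic. Take $\mathbb K=\Q(x,y,\beta)$, and choose $S$ so that $x$, $y$, $X$, $Y$ are $S$-units and $\beta$ is an $S$-integer. The $w_l$ are $S$-units. As $i\to\infty$, we have $s_i\to\infty$, $\nu-s_i\to\infty$ and $\epsilon(u_0)\to0$. So, by \eqref{gaps} and \eqref{exponents}, for fixed $l\ne l'$ the ratio $|w_l/w_{l'}|$ either tends to $0$ or $\infty$, or tends to $1$ without ever equalling $1$. By (II),
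\begin{itemize}
\item[($\ast$)] no non-trivial linear relation over $\mathbb K$ between finitely many of the $w_l$ holds for infinitely many $i$.
\end{itemize}

By its definition, $\Lambda$ is a sum of $O(\nu)$ terms, each a monomial of degree $O(\nu)$ in $x$ and $y$ multiplied by $\pm\beta$, $\pm X$ or $\pm Y$. So $\Lambda$ is an $S$-integer, and $\prod_{v\in S}\max\{1,|\Lambda|_v\}\le c_0^\nu$ for a constant $c_0$ independent of $i$. Fix $J\ge1$ with $c_0x^J<1$. By \eqref{gaps}, both the vectors to which we are about to apply (I) have height $e^{O(\nu)}$. It will therefore suffice to check that the left side of the inequality in (I) decays exponentially in $\nu$.

First take the vector $(\Lambda,w_1,\ldots,w_{4J})$, the form $\ell=\Lambda-\sum_{l\le4J}w_l$, and $m=1$. By the product formula, the left side in (I) is
$$\frac{|\ell|}{|w_1|}\prod_{v\in S}|\Lambda|_v\le4Xx^{n_{J+1}-n_1-1}c_0^\nu\le4Xx^{-1}(c_0x^J)^\nu.$$
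So one non-trivial linear relation between the coordinates holds for infinitely many $i$. By ($\ast$) it involves $\Lambda$, and we can write it as $\Lambda=\sum_{l\le4J}b_lw_l$ with $b_l\in\mathbb K$.

For these $i$, take the vector $(w_1,\ldots,w_{4J+4})$, the form $\ell=\sum_{l\le4J+4}w_l-\sum_{l\le4J}b_lw_l$, and $m=4J+1$. The value of $\ell$ is $-\sum_{l>4J+4}w_l$, so this time the left side in (I) is
$$|\ell|/|w_{4J+1}|\le4Xx^{n_{J+2}-n_{J+1}-1}\le4Xx^{\nu-1}.$$
So (I) gives a relation that contradicts ($\ast$).
\end{proof}

\medskip

The case of rational $\theta$ remains. We handle it with a Perron--Frobenius argument.

\begin{claim}\label{rational}
If $\omega$ and $q$ are algebraic, then $\theta=r/s$ for some coprime positive integers $r<s$, and $z=\omega^{-1/s}$ lies in $\Q(q)$.
\end{claim}

\begin{proof}
Claim~\ref{algebraic} and Lemma~\ref{HM} show that $\theta$ is rational. So $x=z^s$, $y=z^{s-r}$ and $z^r=1/q$.

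Choose a sequence of parameters increasing to $x_0$ along which $U_i(\delta)/Z$ converges, say to $u_i(\delta)$, for each $i$ and each of the finitely many $\delta\in\frac1s\Z\cap[-1,1]$. Put $u_0=\kappa$. The limits satisfy \eqref{U1}--\eqref{U3}, with $u_i$ in place of $U_i$ and $u_0+\sum_{j\in\{1,2,3\}\setminus\{i\}}u_j$ in place of $V_i$. By \eqref{total} and \eqref{limit},
$$u_0+u_1(1)+u_2(1)+u_3(1)=1\qquad\text{and}\qquad u_0=\lambda(z^s)\big(u_1(1)+u_2(1)+u_3(1)\big).$$
If $L$ is trivial, discard $u_0$, which is then $0$. Otherwise adjoin the last equation to \eqref{U1}--\eqref{U3}.

We now have a finite system $\mathbf u=\mathsf M(z)\mathbf u$, where the entries of $\mathsf M$ are rational functions over $\Q$. On expanding $\lambda$ as a series, the system expresses each coordinate $u_\alpha$ as a convergent sum of terms $z^nu_{\alpha'}$ with $n\in\Z$, possibly with repetitions. Say that $\alpha$ \emph{leads to} $\alpha'$ when such a term occurs. Every $u_2(\delta)$ and $u_3(\delta)$ leads to some $u_1(\delta')$, and $u_0$ and every $u_1(\delta')$ lead to $u_1(1)$. Moreover
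\begin{equation}\label{loop}
u_1(1)=z^s\big(u_0+u_1(1)+u_3(1)\big)+z^{s-r}\big(u_0+u_1(1)+u_2(1)\big)\ge z^s.
\end{equation}
So all the coordinates of $\mathbf u$ are positive, and $\det(I-\mathsf M(z))=0$.

Any conjugate of $z$ over $\Q(q)$ has the form $\eta z$ with $\eta^r=1$. The determinant vanishes there too, so $\mathbf u'=\mathsf M(\eta z)\mathbf u'$ for some complex $\mathbf u'\ne0$. Put $\mu_\alpha=u'_\alpha/u_\alpha$. Then $\mu_\alpha$ is a convex combination, with positive weights, of the numbers $\eta^n\mu_{\alpha'}$ coming from the terms $z^nu_{\alpha'}$ in the equation for $u_\alpha$. If $|\mu_\alpha|$ is maximal, then all these numbers equal $\mu_\alpha$. So the maximum is passed along until it is attained at the coordinate $u_1(1)$, and there the term $z^su_1(1)$ in \eqref{loop} forces $\eta^s=1$. Hence $\eta=1$, and $z\in\Q(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
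Here $q=3$ and $\kappa=0$. We have $\omega\ge4$ by Lemma~\ref{discount}, and $\omega\le15$ because $|A|=8$. Suppose $\omega$ is algebraic. By Claim~\ref{rational}, $z$ is rational and $z^r=1/3$. So $r=1$ and $\omega=3^s$, which leaves only $\omega=9$. In that case $\theta=1/2$, $x=1/9$, $y=1/3$, and
$$\tau_k=\frac38\cdot81^{-k},\quad\beta=\frac3{640},\quad\xi=\frac{83}{80},\quad p=\frac{83}{180},\quad t=\frac{1171}{1440},\quad h=0.6542\ldots.$$
The left side of \eqref{key} is then $0.678\ldots$ and the right side is $0.669\ldots$, a contradiction.
\end{proof}

(Solving \eqref{key} numerically, with $y=3x$ and $\kappa=0$, gives $\omega\approx8.83$. We make no use of this.)

\begin{proof}[Proof of Theorem~\ref{general}]
Let $C_0=C_0^{-1}$ be a finite generating set for $K$ that contains $1$, and let $q_0=\omega(K,C_0)$. For $n\ge1$ take $C=C_0^n$, so that $q=q_0^n$.

Suppose $q_0$ is transcendental. The growth series of $F\ast L$ with respect to $A'=\{1,a^{\pm1},b^{\pm1}\}\cup A_L^{\pm1}$ is rational, so $\omega(F\ast L,A')$ is algebraic. The generating set $A'\times C$ of $G$ has growth rate $\omega(F\ast L,A')\,q_0^n$, which is transcendental for every $n$.

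Suppose instead that $q_0$ is algebraic, and use the generating set $A$. If $\omega$ is algebraic, then Claim~\ref{rational} shows that $q/\omega=z^{s-r}$ is a rational power of $q_0$ that lies in $\Q(q_0)$. The numbers $q_0^\rho$ with $\rho\in\Q\cap[-1,0]$ have bounded height, so by Northcott's theorem \cite[\S1.6]{BG} only finitely many of them lie in $\Q(q_0)$. But by Lemma~\ref{discount}, $q/\omega$ is less than $1$ and tends to $1$ as $n\to\infty$. So $\omega$ is transcendental for all large $n$. As $\omega>q_0^n$, it takes infinitely many values.

Taking $L=F_{m-2}$ gives one direction of the statement about $F_m\times K$. For the other, suppose $K$ has subexponential growth. Let $A$ be any finite generating set for $F_m\times K$, and let $A_1$ and $A_2$ be its projections to the factors. Then $\gamma_{A_1}(n)\le\gamma_A(n)\le\gamma_{A_1}(n)\gamma_{A_2}(n)$. So $\omega(F_m\times K,A)=\omega(F_m,A_1)$, which is algebraic because $F_m$ is hyperbolic.
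\end{proof}

\begin{thebibliography}{ECH+92}

\bibitem[BG06]{BG}
E.~Bombieri and W.~Gubler.
\newblock {\em Heights in Diophantine Geometry}.
\newblock Cambridge Univ. Press, 2006.

\bibitem[BL23]{BL}
Y.~Bugeaud and M.~Laurent.
\newblock Transcendence and continued fraction expansion of values of Hecke--Mahler series.
\newblock {\em Acta Arith.}, 209:59--90, 2023.

\bibitem[BO24]{BO}
C.~Bodart and D.~Osin.
\newblock Finitely presented groups with transcendental spectral radius.
\newblock {\em arXiv:2404.17840}, 2024.

\bibitem[Can84]{Cannon}
J.~W. Cannon.
\newblock The combinatorial structure of cocompact discrete hyperbolic groups.
\newblock {\em Geom. Dedicata}, 16:123--148, 1984.

\bibitem[CS63]{CS}
N.~Chomsky and M.-P. Sch\"utzenberger.
\newblock The algebraic theory of context-free languages.
\newblock In {\em Computer Programming and Formal Systems}, pages 118--161. North-Holland, 1963.

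\bibitem[ECH+92]{ECHLPT}
D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S. Paterson, and W.~P. Thurston.
\newblock {\em Word Processing in Groups}.
\newblock Jones and Bartlett, 1992.

\bibitem[EP22]{EP}
A.~Elvey Price.
\newblock A Cayley graph for $F_2\times F_2$ which is not minimally almost convex.
\newblock {\em Internat. J. Algebra Comput.}, 2022.

\bibitem[Ers04]{Erschler}
A.~Erschler.
\newblock Growth rates of small cancellation groups.
\newblock In {\em Random Walks and Geometry}, pages 421--430. de Gruyter, 2004.

\bibitem[HR24]{HR}
N.~Hoda and T.~Riley.
\newblock Strong shortcuts, generating sets, and isometric circles in asymptotic cones.
\newblock arXiv preprint, October 2024.

\bibitem[KT18]{KT}
A.~Kolpakov and A.~Talambutsa.
\newblock Spherical and geodesic growth rates of right-angled Coxeter and Artin groups are Perron numbers.
\newblock {\em arXiv:1809.09591}, 2018.

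\bibitem[LOW22]{LOW1}
F.~Luca, J.~Ouaknine, and J.~Worrell.
\newblock On the transcendence of a series related to Sturmian words.
\newblock {\em arXiv:2204.08268}, 2022.

\bibitem[LOW24]{LOW2}
F.~Luca, J.~Ouaknine, and J.~Worrell.
\newblock Transcendence of Hecke--Mahler series.
\newblock {\em arXiv:2412.07908}, 2024.

\bibitem[LvdP77]{LP}
J.~H. Loxton and A.~J. van der Poorten.
\newblock Arithmetic properties of certain functions in several variables III.
\newblock {\em Bull. Austral. Math. Soc.}, 16(1):15--47, 1977.

\bibitem[Sto96]{Stoll}
M.~Stoll.
\newblock Rational and transcendental growth series for the higher Heisenberg groups.
\newblock {\em Invent. Math.}, 126:85--109, 1996.

\end{thebibliography}

\end{document}
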